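\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A pinching estimate for the soliton defect and the stability of the Bryant soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The basic model for Type II singularities of the Ricci flow is the Bryant soliton \cite{Bry}. This is the complete, rotationally symmetric, positively curved metric $\bar g$ on $\mathbb{R}^{n}$, $n\geq3$, which for some function $f$ satisfies
\begin{equation}
\overline{Rc}=\bar\nabla^{2}f,\qquad \bar R+|\bar\nabla f|^{2}=1. \label{soliton}
\end{equation}
It forms at the tip of a degenerate neckpinch \cite{AIK}, and Brendle \cite{B3} showed that in dimension $3$ it is the only noncompact singularity model with positive curvature.

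Much less is known about the dynamical question of which metrics near $\bar g$ flow back to $\bar g$. The difficulty comes from the end. At distance $s$ from the tip the soliton is a neck of radius about $\sqrt{s}$, with $\bar R$ comparable to $1/s$. This neck collapses at time about $s$, just as the tip arrives. A perturbation placed there does not disperse, but is amplified and then delivered to the tip. The closest earlier work known to us is that of Deruelle \cite{D}, who proved dynamical stability of strictly linearly stable steady solitons. His perturbations are square integrable against $e^{f}$, and so must decay exponentially in the mean.\footnote{For the bowl soliton of mean curvature flow, where a scalar comparison principle is available, stability was proved by Clutterbuck, Schn\"urer and Schulze \cite{CSS}.} In this paper we treat perturbations that decay polynomially or not at all, in every dimension, and we locate the borderline between stability and instability.

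Recall the estimate of Anderson and Chow \cite{AC}. If $g(t)$ is a $3$-dimensional Ricci flow with $R>0$ and $k$ solves the linearized Ricci flow equation
\begin{equation}
\frac{\partial}{\partial t}k_{ij}=\Delta k_{ij}+2R_{pijq}k_{pq}-R_{ip}k_{pj}-R_{jp}k_{pi}, \label{lich}
\end{equation}
then
\begin{equation}
\frac{\partial}{\partial t}\frac{|k|^{2}}{R^{2}}\leq\Delta\frac{|k|^{2}}{R^{2}}+\frac{2}{R}\nabla R\cdot\nabla\frac{|k|^{2}}{R^{2}}. \label{AC}
\end{equation}
This has been used in the uniqueness and symmetry theorems of Brendle \cite{B1,B3}, Bamler and Kleiner \cite{BK}, and Lai \cite{L2}.

Recall also that if $u$ solves the heat equation along a Ricci flow, then both $Rc$ and $\nabla^{2}u$ solve (\ref{lich}). So does the \emph{soliton defect}
\[
S=Rc-\nabla^{2}u .
\]
The analogous tensor for expanders was used by Deruelle, Schulze and Simon \cite{DSS} and by Chan, Lee and Peachey \cite{CLP} to study flows coming out of cones.

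Our approach is to apply the idea of (\ref{AC}) to $S$. The equation for $S$ is exactly linear along the perturbed flow, so no gauge has to be chosen and there are no quadratic errors. Once $|S|/R$ is known to be small, the maximum principle controls $R+|\nabla u|^{2}$, and with it the curvature.\footnote{This use of $R+|\nabla u|^{2}$ goes back to the work of Hamilton \cite{H1} and Wu \cite{W} on surfaces.} For $n\geq4$ we need a substitute for (\ref{AC}). Those in \cite{B2} and \cite{CLP} use $Rc$ as a barrier and assume a sign condition on the curvature. Our perturbations may destroy that sign, since the radial curvature of $\bar g$ is much smaller than $\bar R$ on the end. We keep $Rc$ as the barrier but order tensors by a circular cone, which gives an estimate under an open condition on the curvature.

For a smooth symmetric $2$-tensor $h$ on $\mathbb{R}^{n}$, let
\[
\Vert h\Vert_{x}=\bar R^{-1}|\bar\nabla h|+\sum_{j=0}^{6}\bar R^{-j/2}|\bar\nabla^{j}h|\quad\text{at }x,\qquad\Vert h\Vert=\sup_{x}\Vert h\Vert_{x}.
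\]
The sum is the scale-invariant $C^{6}$ norm. Only the first term asks for more.\medskip

\noindent\textbf{Main Theorem}. \emph{For each $n\geq3$ there are $\varepsilon_{0}>0$ and $C<\infty$ with the following property. If $\Vert h\Vert\leq\varepsilon_{0}$, then the Ricci flow with $g(0)=\bar g+h$ exists for all $t\geq0$, and}
\[
\Big|\sup_{\mathbb{R}^{n}}R(\cdot,t)-1\Big|\leq C\Vert h\Vert .
\]
\emph{Moreover, there are points $p(t)$ for which the following hold.}

\emph{(a) Given any neighborhood of $(\mathbb{R}^{n},\bar g,0)$ in the pointed $C^{4}$ topology, $(\mathbb{R}^{n},g(t),p(t))$ lies in it for all $t\geq0$, provided $\Vert h\Vert$ is small enough.}

\emph{(b) If $\Vert h\Vert_{x}\rightarrow0$ as $x\rightarrow\infty$, then $(\mathbb{R}^{n},g(t),p(t))$ converges smoothly to $(\mathbb{R}^{n},\bar g,0)$ as $t\rightarrow\infty$.}\medskip

No symmetry of $h$ is assumed. The example $h=\varepsilon\bar g$ shows that (b) needs some condition at infinity. For power-law decay the theorem reads as follows.

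\begin{corollary}
Let $\gamma>1/2$. If $|\bar\nabla^{j}h|\leq\varepsilon(1+s)^{-\gamma-j/2}$ for $0\leq j\leq6$, with $\varepsilon=\varepsilon(n)$ small, then the Ricci flow from $\bar g+h$ converges to the Bryant soliton.
\end{corollary}

The first term in the norm is exactly the borderline.

\begin{proposition}
\label{sharp}There is $C=C(n)$ such that for all $\eta>0$ and $\Lambda<\infty$ one can find $h$, with compact support arbitrarily far from the tip, satisfying
\[
\sum_{j=0}^{6}\bar R^{-j/2}|\bar\nabla^{j}h|\leq\eta,\qquad|\bar\nabla h|\leq C\bar R,
\]
for which the Ricci flow from $\bar g+h$ has $|Rm|>\Lambda$ at some point and time.
\end{proposition}

Thus the Bryant soliton is unstable in the scale-invariant $C^{6}$ norm, and the weight $\bar R^{-1}$ cannot be replaced by any weight of smaller order.

In dimension $3$ the long time existence holds far from any soliton, with an explicit constant.

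\begin{theorem}
\label{three}Let $(M^{3},g_{0})$ be complete, with bounded curvature and $R>0$. Suppose that a function $u_{0}$ with bounded gradient satisfies $|Rc-\nabla^{2}u_{0}|\leq\beta R$, where $\beta<1/\sqrt{3}$. Then the Ricci flow from $g_{0}$ exists for all $t\geq0$, the inequality $|S|\leq\beta R$ persists, and
\[
R\leq(1-\sqrt{3}\beta)^{-2}\sup_{t=0}\left(R+|\nabla u_{0}|^{2}\right).
\]
\end{theorem}

The round sphere with $u_{0}=0$ shows that $1/\sqrt{3}$ is optimal. Theorem \ref{three} applies in particular near Lai's flying wings \cite{L1}. We do not prove convergence in that case.

In \S\ref{defect} we collect background material. In \S\ref{pinch} we prove the pinching estimate and Theorem \ref{three}. The Main Theorem is proved in \S\S\ref{stab}--\ref{conv}, and Proposition \ref{sharp} in \S\ref{border}. The argument rests on an algebraic inequality (Lemma \ref{algebra}), whose proof is left to \S\ref{alg}.

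\section{The soliton defect\label{defect}}

This section fixes notation and lists the results that we quote. All Ricci flows are complete, with curvature bounded on compact time intervals, so the maximum principle applies to subsolutions that are bounded above. We write $\square=\partial_{t}-\Delta$. Inequalities for norms of tensors hold in the barrier sense. Unless indicated otherwise, $C$ depends only on $n$.

For symmetric $2$-tensors $k,l$ let
\[
Q(k,l)=R_{pijq}k_{ij}l_{pq},\qquad V=2\max_{|k|=1}Q(k,k).
\]
The sign convention is that $Q(k,g)=\langle Rc,k\rangle$. A solution of (\ref{lich}) satisfies
\begin{equation}
\square\tr k=2\langle Rc,k\rangle,\qquad\square|k|\leq\frac{2Q(k,k)}{|k|}\leq V|k|. \label{norm}
\end{equation}
The algebraic fact behind (\ref{AC}) is that
\begin{equation}
R\,Q(k,k)\leq|Rc|^{2}|k|^{2}\qquad\text{when }n=3. \label{ACalg}
\end{equation}

Let $u_{0}$ have bounded gradient and Hessian, and let $u$ be the solution of $\square u=0$ with initial value $u_{0}$ for which $u-u_{0}$ is bounded on compact time intervals. By the usual Bernstein estimates, $\nabla u$ and $\nabla^{2}u$ are also bounded on such intervals. The tensors $Rc$ and $\nabla^{2}u$ solve (\ref{lich}) (see \cite{CLN}, Chapter 2), hence so does $S$. We also have
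\begin{equation}
\square R=2|Rc|^{2},\qquad\square|\nabla u|^{2}=-2|\nabla^{2}u|^{2}. \label{scalars}
\end{equation}
We put $H=R+|\nabla u|^{2}$.

Next write $\bar g=ds^{2}+\bar r(s)^{2}g_{S^{n-1}}$. The functions $\bar r$ and $f$ are increasing and $\bar R$ is strictly decreasing. As $s\rightarrow\infty$,
\begin{equation}
(\bar r^{2})^{\prime}\rightarrow2(n-2),\qquad f^{\prime}\rightarrow1,\qquad s\bar R\rightarrow\tfrac{n-1}{2}, \label{asym}
\end{equation}
and the metric, rescaled by $\bar R$, converges smoothly to the round cylinder $S^{n-1}\times\mathbb{R}$ (see \cite{Bry} and \cite{C}, Chapter 1).

Let $a$ and $b$ be the radial and the spherical sectional curvatures of $\bar g$. Then
\begin{equation}
0<a\leq b. \label{ab}
\end{equation}
Indeed, $b^{\prime}=2(\bar r^{\prime}/\bar r)(a-b)$ and $\bar R=2(n-1)(a-b)+n(n-1)b$. Therefore
\[
2(n-1)\left(\bar r^{n}(a-b)\right)^{\prime}=\bar r^{n}\bar R^{\prime}\leq0 .
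\]

Let $\mathcal{M}$ be the family consisting of the cylinder and of the Bryant soliton with an arbitrary base point, each scaled so that $R=1$ at the base point. It is compact in the pointed smooth topology. We say that $(x,t)$ is \emph{$\delta$-standard} if $R(x,t)>0$ and the metric $R(x,t)g(t)$, based at $x$, is $\delta$-close in $C^{4}$ to a member of $\mathcal{M}$ on the ball of radius $\delta^{-1}$. A flow is $\delta$-standard if all of its points are. For small $\delta$, at such a point we have
\begin{equation}
|Rm|\leq CR,\quad|\nabla R|\leq CR^{3/2},\quad|\partial_{t}R|\leq CR^{2},\quad\operatorname{vol}B(x,\rho)\geq\rho^{n}/C \label{std}
\end{equation}
for $\rho\leq R^{-1/2}$. If $n\geq4$, the isotropic curvature there is at least $R/C$, because by (\ref{ab}) the model curvature tensors are nonnegative combinations of those of the sphere and the cylinder.

\begin{lemma}
\label{normalize}If a multiple of a member of $\mathcal{M}$ carries a function $u$ with $Rc=\nabla^{2}u$ and $R+|\nabla u|^{2}=1$, then it is isometric to $\bar g$.
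\end{lemma}

\textbf{Proof}. On the cylinder, integrating the tangential trace of $Rc=\nabla^{2}u$ over a cross-section gives a contradiction. On $c\bar g$ there are no parallel vector fields, so $u-f$ is constant and $R+|\nabla u|^{2}=1/c$. \textbf{q.e.d.}\medskip

We use Shi's existence theorem \cite{S} and the uniqueness theorem of Chen and Zhu \cite{CZ} for complete metrics of bounded curvature. We use Shi's local derivative estimates in the form that extends to the initial time for those derivatives of $Rm$ which are initially bounded (\cite{MT}, Theorem 3.29). Two further results are needed.\medskip

\noindent\textbf{Pseudolocality} (\cite{P}, Theorem 10.3, and \cite{Lu}). \emph{For each $v>0$ there is $\epsilon>0$ such that, if at $t=0$ we have $|Rm|\leq\rho^{-2}$ on $B(x,\rho)$ and $\operatorname{vol}B(x,\rho)\geq v\rho^{n}$, then $|Rm|\leq(\epsilon\rho)^{-2}$ on $B_{t}(x,\epsilon\rho)$ for all $t\leq(\epsilon\rho)^{2}$ at which the flow is defined.}\medskip

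\noindent\textbf{Classification}. \emph{Let $g(t)$ be a complete, noncompact, nonflat ancient solution with bounded curvature which is $\kappa$-noncollapsed on all scales. If $n\geq4$, assume that its isotropic curvature is at least a positive multiple of $R$. Then it is a Bryant soliton, a shrinking cylinder, or a quotient of a shrinking cylinder.}\medskip

For $n=3$ such a solution has nonnegative curvature by the Hamilton--Ivey estimate, and the statement is Brendle's theorem \cite{B3}. For $n\geq4$ it is the theorem of Brendle and Naff \cite{BN}. Their additional hypothesis, weakly PIC2, holds automatically by \cite{BT}, Corollary 1.2 (see \cite{CL} for $n=4$ and $n\geq12$).

\section{Proof of the pinching estimate\label{pinch}}

Fix $c=\sqrt{3}/2$. We call a curvature tensor \emph{admissible} if $R>0$, $|Rc|^{2}\leq\frac{2}{3}R^{2}$, and
\begin{equation}
Q(p,p)\leq c^{2}(\tr p)\langle Rc,p\rangle\qquad\text{whenever }|p|=c\tr p. \label{adm}
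\end{equation}

\begin{proposition}
\label{pinching}Suppose that the curvature of $g(t)$ is admissible on $M\times[0,T]$. If $k$ is a bounded solution of (\ref{lich}) with $|k|\leq\beta R$ at $t=0$, then $|k|\leq C\beta R$ on $M\times[0,T]$.
\end{proposition}

\textbf{Proof}. Let
\[
p=A\,Rc\pm k,\qquad A=\frac{(1+\sqrt{n})\beta}{c-\sqrt{2/3}},\qquad\Theta(p)=|p|-c\tr p .
\]
Then $p$ solves (\ref{lich}) and $\Theta(p)\leq0$ at $t=0$. Where $\Theta(p)>0$ we have $p\neq0$, and (\ref{norm}) gives
\[
\square\,\Theta(p)\leq2F(p),\qquad F(p)=\frac{Q(p,p)}{|p|}-c\langle Rc,p\rangle .
\]
With $F(0)=0$, the function $F$ is Lipschitz in $p$ with constant $C|Rm|$. By (\ref{adm}) it is nonpositive where $\Theta=0$.

If $\Theta(p)>0$, then $\Theta(p+\sigma g)\leq0$ for $\sigma=\Theta(p)/(cn-\sqrt{n})$. So $p$ lies within distance $C\Theta(p)$ of a zero of $\Theta$, and
\[
\square\,\Theta(p)\leq C|Rm|\,\Theta(p).
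\]
The maximum principle yields $\Theta(p)\leq0$ for all $t$. Adding the inequalities for the two signs,
\[
2|k|\leq|A\,Rc+k|+|A\,Rc-k|\leq2cAR .
\]
\textbf{q.e.d.}\medskip

We next turn a bound for the defect into a bound for the curvature.

\begin{lemma}
\label{Hbound}If $|S|\leq\beta R$ on $M\times[0,T]$ and $\theta=\sqrt{n}\beta<1$, then
\[
(1+\theta)^{-2}\inf_{t=0}H\leq H\leq(1-\theta)^{-2}\sup_{t=0}H .
\]
\end{lemma}

\textbf{Proof}. Since $R\leq\sqrt{n}|Rc|$, we have $(1-\theta)|Rc|\leq|\nabla^{2}u|\leq(1+\theta)|Rc|$. By (\ref{scalars}),
\[
\square\left(R+(1-\theta)^{-2}|\nabla u|^{2}\right)\leq0\leq\square\left(R+(1+\theta)^{-2}|\nabla u|^{2}\right).
\]
Now apply the maximum principle. \textbf{q.e.d.}\medskip

\noindent\textbf{Proof of Theorem \ref{three}}. By (\ref{ACalg}), $VR\leq2|Rc|^{2}$. Hence
\[
\square\left(|S|-\beta R\right)\leq V|S|-2\beta|Rc|^{2}\leq V\left(|S|-\beta R\right).
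\]
As $V$ is bounded on compact time intervals, $|S|\leq\beta R$ for as long as the flow exists. Lemma \ref{Hbound} gives the bound for $R$. The Hamilton--Ivey estimate (\cite{H2}, \S24) then bounds $|Rm|$, so the flow exists for all time. \textbf{q.e.d.}\medskip

The following lemma, proved in \S\ref{alg}, makes Proposition \ref{pinching} available near the Bryant soliton.

\begin{lemma}
\label{algebra}Consider the rotationally symmetric curvature tensors with radial curvature $a$ and spherical curvature $b$, where $0\leq a\leq b$ and $b>0$. They satisfy $V\leq R$, with strict inequality if $a>0$. Moreover, every curvature tensor sufficiently close to one of them with $R=1$ is admissible.
\end{lemma}

In particular, the curvature is admissible at $\delta$-standard points when $\delta$ is small.

\section{Proof of stability\label{stab}}

Let $g(0)=\bar g+h$ with $\varepsilon=\Vert h\Vert$ small, and let $u$ solve the heat equation with $u_{0}=f$. At $t=0$ we have $|R-\bar R|\leq C\varepsilon\bar R$ and
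\begin{align*}
|Rc-\overline{Rc}| & \leq C\left(|\bar\nabla^{2}h|+|\bar\nabla h|^{2}+\bar R|h|\right),\\
|\nabla^{2}f-\bar\nabla^{2}f| & \leq C|\bar\nabla h||\bar\nabla f|\leq C|\bar\nabla h| .
\end{align*}
The second line is the only place where the first term of the norm is used. By (\ref{soliton}),
\begin{equation}
|S|/R+|H-1|\leq C\Vert h\Vert_{x}\qquad\text{at }(x,0). \label{initial}
\end{equation}

We fix a small $\delta_{0}=\delta_{0}(n)$ in Lemmas \ref{local} and \ref{ancient} below, and take $\varepsilon$ small in terms of it. On any interval $[0,T]$ on which the flow is $\delta_{0}$-standard, Proposition \ref{pinching} and Lemma \ref{Hbound} give
\begin{equation}
|S|\leq C\varepsilon R,\qquad|H-1|\leq C\varepsilon, \label{main}
\end{equation}
with $C$ independent of $T$. In particular $R\leq2$. It remains to show that the flow stays standard.

\begin{lemma}
\label{local}There are $\delta_{0},c_{0},c_{1}>0$, depending only on $n$, such that the following holds. Suppose that on $[0,T]$ the flow is $\delta_{0}$-standard, $|S|\leq R$ and $|H-1|\leq\frac{1}{10}$. If $R(x,t)\leq c_{0}$, then
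\[
R\leq2R(x,t)\qquad\text{on }B_{t}\left(x,c_{1}/R(x,t)\right)\times[0,t].
\]
\end{lemma}

\textbf{Proof}. Note that $|\nabla^{2}u|\leq2R$. Fix a small $\eta>0$. We claim that if $\delta_{0}$ and $c_{0}$ are small, then every point $y$ with $R\leq2c_{0}$ is the center of an $\eta$-neck on which the direction of $\nabla u$ is $\eta$-close to the axis. Here an $\eta$-neck is a region where the member of $\mathcal{M}$ in the definition of $\eta$-standard can be taken to be the cylinder.

If not, take counterexamples with $\delta_{0},c_{0}\rightarrow0$ and rescale them so that $R(y)=1$. A subsequence converges to a member of $\mathcal{M}$. On rescaled balls of fixed radius the unscaled curvature tends to zero, so $|\nabla u|^{2}\geq\frac{4}{5}$ there. The unit vector field in the direction of $\nabla u$ has unscaled derivative $O(R)$, which becomes $O(R^{1/2})$ after rescaling. Thus the limit has a parallel unit vector field. It must be the cylinder, with the field along the axis. This proves the claim.

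For small $\eta$ there are two consequences at such a point $y$. First,
\[
\partial_{t}R=\Delta R+2|Rc|^{2}>0 .
\]
Second, the component $\Sigma_{y}$ of the level set of $u$ through $y$ is a cross-section of the neck. Its area is $(1+O(\eta))\,a_{n}R(y)^{-(n-1)/2}$, where $a_{n}$ is a dimensional constant.

Let $\gamma$ be a unit speed curve from $x$, at time $t$, along which $R\leq2R(x,t)$. The spheres $\Sigma_{\gamma(\sigma)}$ move with normal speed at most $2$, and their mean curvature is at most $CR(x,t)$ in absolute value. So the logarithm of their area changes by at most $CR(x,t)\sigma$. If $\sigma\leq c_{1}/R(x,t)$ with $c_{1}$ small, it follows that $R(\gamma(\sigma),t)\leq\frac{3}{2}R(x,t)$. By continuity the asserted bound holds on the ball at time $t$. It holds at earlier times because $\partial_{t}R>0$ wherever $R\leq2c_{0}$. \textbf{q.e.d.}

\begin{lemma}
\label{ancient}If $\delta_{0}$ is small, then a noncompact $2\delta_{0}$-standard ancient solution with bounded curvature is a Bryant soliton or a shrinking cylinder.
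\end{lemma}

\textbf{Proof}. By (\ref{std}) and the remark after it, the Classification applies. A nontrivial noncompact quotient of the cylinder, scaled to have $R=1$, contains a noncontractible loop of length at most $C$. In members of $\mathcal{M}$, loops of length at most $2C$ through the base point contract within a uniformly bounded distance. So such a quotient is not $2\delta_{0}$-standard. \textbf{q.e.d.}

\begin{lemma}
\label{limits}Let $\Vert h_{i}\Vert\rightarrow0$, and suppose that the flows $g_{i}$ from $\bar g+h_{i}$ are $\delta_{0}$-standard on $[0,t_{i}]$. Let $x_{i}$ be any points and put $R_{i}=R(x_{i},t_{i})$. Then a subsequence of $(\mathbb{R}^{n},R_{i}g_{i}(t_{i}),x_{i})$ converges in $C^{4}$ to a member of $\mathcal{M}$, and $\nabla^{j}Rm$ is uniformly bounded on balls of fixed radius for $j\leq4$.

If $R_{i}$ is bounded away from zero, then a subsequence of $(\mathbb{R}^{n},g_{i}(t_{i}),x_{i})$ converges to $\bar g$ with some base point.
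\end{lemma}

\textbf{Proof}. Rescale the flows parabolically by $R_{i}$ about $(x_{i},t_{i})$. They are then defined on $[-R_{i}t_{i},0]$. After passing to a subsequence, their curvature is uniformly bounded throughout this time interval on final-time balls whose radii tend to infinity. If $R_{i}\rightarrow0$ this follows from Lemma \ref{local}, and otherwise from $R\leq2$.

Before rescaling, the initial metrics satisfy $|\nabla^{j}Rm|\leq CR^{1+j/2}$ for $j\leq4$. So Shi's estimates bound these derivatives up to the initial time. With the volume bound in (\ref{std}), a subsequence converges to a complete, noncompact, $2\delta_{0}$-standard flow with bounded curvature.

If $R_{i}t_{i}\rightarrow\infty$, the limit is ancient and Lemma \ref{ancient} applies. If $R_{i}t_{i}$ stays bounded, then $R(x_{i},0)/R_{i}$ is bounded above and below, the lower bound coming from $|\partial_{t}R^{-1}|\leq C$. Since $\Vert h_{i}\Vert\rightarrow0$, the initial metric of the limit is a multiple of a member of $\mathcal{M}$. By uniqueness the limit flow is a Bryant soliton or a shrinking cylinder. In both cases its final slice belongs to $\mathcal{M}$.

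If $R_{i}$ is bounded away from zero, the rescaling may be omitted. By (\ref{main}), the functions $u_{i}(\cdot,t_{i})-u_{i}(x_{i},t_{i})$ subconverge to a function with $Rc=\nabla^{2}u$ and $H=1$. Now use Lemma \ref{normalize}. \textbf{q.e.d.}\medskip

\noindent\textbf{Proof of the Main Theorem, except for (b)}. We claim that for small $\varepsilon$ the flow exists and is $\delta_{0}$-standard for all time. It is so at $t=0$.

Suppose that the claim fails for a sequence with $\Vert h_{i}\Vert\rightarrow0$. Let $T_{i}<\infty$ be the supremum of the times up to which $g_{i}$ is $\delta_{0}$-standard. The curvature is bounded up to time $T_{i}$, so the flow extends beyond it. Choose $t_{i}\leq T_{i}\leq t_{i}^{\prime}$ with $t_{i}^{\prime}-t_{i}\rightarrow0$, and points $x_{i}$, such that $g_{i}$ is $\delta_{0}$-standard on $[0,t_{i}]$ but $(x_{i},t_{i}^{\prime})$ is not $\delta_{0}$-standard.

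Rescale by $R(x_{i},t_{i})\leq2$ and apply Lemma \ref{limits}. Pseudolocality and Shi's estimates bound $\nabla^{j}Rm$, $j\leq4$, on balls of fixed radius between the times $t_{i}$ and $t_{i}^{\prime}$. Hence the slices at these two times have the same $C^{4}$ limit, which lies in $\mathcal{M}$. This contradicts the choice of $x_{i}$ and proves the claim.

Thus (\ref{main}) holds for all $t\geq0$. Since $\partial_{t}u$ is bounded, $u(\cdot,t)$ is proper and bounded below. Let $p(t)$ be a minimum point. There we have $R=H\geq1-C\varepsilon$, while $R\leq H\leq1+C\varepsilon$ everywhere. This is the asserted estimate for $\sup R$.

Finally, apply Lemma \ref{limits} with $x_{i}=p(t_{i})$ and arbitrary $t_{i}$. The limit is $\bar g$, based at a point where $\bar R=1$, that is, at the origin. This proves (a). \textbf{q.e.d.}

\section{Proof of convergence\label{conv}}

We show that the influence of a compact part of the initial data decays exponentially. The barrier is built from $u$.

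\begin{lemma}
\label{barrier}There are positive constants $\lambda,\mu,\nu$, depending only on $n$, such that for small $\varepsilon$ the function $\varphi=e^{\mu t-\lambda u}$ satisfies
\[
\square\varphi\geq(V+\nu)\varphi,\qquad0<\varphi\leq Ce^{-\nu t}.
\]
\end{lemma}

\textbf{Proof}. First consider the soliton itself. By (\ref{ab}) and Lemma \ref{algebra}, $\bar V<\bar R$. So $\bar V\leq(1-\sigma)\bar R$ on the compact set $\{\bar R\geq\frac{1}{4}\}$, for some $\sigma>0$. Choose $\lambda\in(\frac{1}{2},1)$ with $1-\lambda^{2}\leq\sigma$. Then $\bar V+\lambda^{2}(1-\bar R)\leq\lambda^{2}$ on this set, and everywhere
\[
\bar V+\lambda^{2}(1-\bar R)\leq\mu_{0}:=\tfrac{1}{4}(1+3\lambda^{2}).
\]
Note that $\lambda^{2}<\mu_{0}<\lambda$. Put $\nu=(\lambda-\mu_{0})/4$ and $\mu=\mu_{0}+2\nu$, so that $\lambda=\mu+2\nu$.

For small $\varepsilon$ the perturbed flow satisfies
\begin{equation}
V+\lambda^{2}|\nabla u|^{2}\leq\mu_{0}+\nu\qquad\text{on }\mathbb{R}^{n}\times[0,\infty). \label{Vbound}
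\end{equation}
To see this, write $|\nabla u|^{2}=H-R$ and consider points $(x_{i},t_{i})$ in flows with $\Vert h_{i}\Vert\rightarrow0$. If $R(x_{i},t_{i})\rightarrow0$, the left side of (\ref{Vbound}) tends to $\lambda^{2}$. Otherwise, by Lemma \ref{limits}, it subconverges to a value of $\bar V+\lambda^{2}(1-\bar R)$. In both cases the limit is at most $\mu_{0}$.

Since $\square\varphi=(\mu-\lambda^{2}|\nabla u|^{2})\varphi$, the first assertion follows from (\ref{Vbound}).

At a minimum point of $u$ we have $\partial_{t}u=R-\tr S\geq1-C\varepsilon$. Hence $u\geq\min f+(1-C\varepsilon)t$. The second assertion follows once $\lambda(1-C\varepsilon)\geq\mu+\nu$. \textbf{q.e.d.}\medskip

\noindent\textbf{Proof of part (b) of the Main Theorem}. Let $\eta>0$ be small. By (\ref{initial}) there is a compactly supported cutoff function $\chi$, with $0\leq\chi\leq1$, such that at $t=0$ we have $|S|\leq\eta R$ and $|H-1|\leq\eta$ wherever $\chi\neq1$.

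By linearity $S=S_{1}+S_{2}$, where $S_{1}$ and $S_{2}$ are the solutions of (\ref{lich}), bounded on compact time intervals, with initial values $(1-\chi)S$ and $\chi S$. Proposition \ref{pinching} gives $|S_{1}|\leq C\eta R$. By (\ref{norm}) and Lemma \ref{barrier}, $|S_{2}|\leq B\varphi$. Here and below, $B$, $B^{\prime}$, $B^{\prime\prime}$ may depend on $\eta$ and $h$, but not on $t$. Thus
\begin{equation}
|S|\leq C\eta R+B\varphi . \label{Sdecay}
\end{equation}

Let $\theta=\sqrt{n}\,C\eta<\frac{1}{2}$. By (\ref{Sdecay}),
\[
(1-\theta)|Rc|-B\varphi\leq|\nabla^{2}u|\leq(1+\theta)|Rc|+B\varphi .
\]
All terms here are uniformly bounded, so (\ref{scalars}) gives
\begin{align*}
\square\left(R+(1-\theta)^{-2}|\nabla u|^{2}\right) & \leq B^{\prime}\varphi,\\
\square\left(R+(1+\theta)^{-2}|\nabla u|^{2}\right) & \geq-B^{\prime}\varphi .
\end{align*}
We have $V\geq0$, hence $\square\varphi\geq\nu\varphi$. Also $\varphi(\cdot,0)$ has a positive lower bound on the support of $\chi$. For large $B^{\prime\prime}$ the maximum principle therefore yields
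\[
(1+\theta)^{-2}(1-\eta)-B^{\prime\prime}\varphi\leq H\leq(1-\theta)^{-2}(1+\eta)+B^{\prime\prime}\varphi .
\]
Letting $t\rightarrow\infty$ and then $\eta\rightarrow0$ here and in (\ref{Sdecay}), we obtain
\begin{equation}
\sup_{\mathbb{R}^{n}}\left(|S|+|H-1|\right)\rightarrow0\qquad\text{as }t\rightarrow\infty. \label{limit}
\end{equation}

Now let $t_{i}\rightarrow\infty$. The flows based at $(p(t_{i}),t_{i})$ have bounded curvature and are noncollapsed at the base point. So they subconverge smoothly to an ancient solution as in Lemma \ref{ancient}. By (\ref{limit}), its final slice carries a function with $Rc=\nabla^{2}u$ and $H=1$ that has a critical point at the base point. By Lemma \ref{normalize}, this slice is $(\mathbb{R}^{n},\bar g,0)$. Since the sequence $t_{i}$ was arbitrary, (b) follows. \textbf{q.e.d.}

\section{Perturbations at the borderline\label{border}}

\noindent\textbf{Proof of Proposition \ref{sharp}}. We flatten a stretch of the end into an exact cylinder. All of it then collapses at nearly the same time, and this is incompatible with a curvature bound.

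Fix a compactly supported function $\chi$ on $\mathbb{R}$ with $\chi^{\prime}\geq-1$ and $\chi(y)=-y$ on $[0,1]$. For small $\eta$ and large $L$, put $\ell=\eta L$ and
\[
\sigma(s)=s+\ell\,\chi\!\left(\frac{s-L}{\ell}\right),\qquad g_{0}=ds^{2}+\bar r(\sigma(s))^{2}g_{S^{n-1}} .
\]
The function $\sigma$ is nondecreasing and equals $L$ on $[L,L+\ell]$. The tensor $h=g_{0}-\bar g$ is supported in $L/2\leq s\leq2L$. By (\ref{asym}),
\[
|h|\leq C\eta,\qquad|\bar\nabla h|\leq C/L\leq C\bar R .
\]
On the support of $h$, both metrics converge smoothly to cylinders at the scale $\sqrt{L}$. So $\bar R^{-j/2}|\bar\nabla^{j}h|\rightarrow0$ for each $j\geq1$ as $L\rightarrow\infty$. After renaming $\eta$, the stated bounds for $h$ hold.

Let $T=\bar r(L)^{2}/(2(n-2))$, so that $T/L\rightarrow1$. Suppose that, for arbitrarily large $L$, the flow from $g_{0}$ satisfies $|Rm|\leq\Lambda$ on $[0,T+1]$. Let $u$ solve the heat equation with $u_{0}=f$. Then $|\nabla u|\leq1$, and the Bernstein estimate gives
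\begin{equation}
|\partial_{t}u|\leq C(\Lambda)\qquad\text{for }t\geq1. \label{ut}
\end{equation}
Put $z_{0}=f(L)$ and $z_{1}=f(L+\ell)$, so that $z_{1}-z_{0}\geq\eta L/2$. We estimate $u$ at time $T+1$ in two ways.

First, the flow is rotationally symmetric by uniqueness. The radius $r$ of the orbits satisfies
\[
\square r^{2}=-2(n-2)-4|\nabla r|^{2}\leq-2(n-2).
\]
At $t=0$,
\[
r^{2}\leq2(n-2)T+C(f-z_{1})_{+}\leq2(n-2)T+C\sqrt{L}\,e^{(f-z_{1})/\sqrt{L}} .
\]
Since $|\nabla u|\leq1$, the function $\exp\big((u-z_{1})/\sqrt{L}+t/L\big)$ is a supersolution of the heat equation. The maximum principle gives
\[
0\leq r^{2}\leq2(n-2)(T-t)+C\sqrt{L}\,\exp\!\left(\frac{u-z_{1}}{\sqrt{L}}+\frac{t}{L}\right).
\]
At $t=T+1$ this implies
\begin{equation}
u(\cdot,T+1)\geq z_{1}-C\sqrt{L}\log L\qquad\text{everywhere.} \label{ulow}
\end{equation}

Second, fix $\theta\in(0,1)$ and a point $x$ with $s=L$. Consider the flows $L^{-1}g(Lt)$ based at $x$. Their initial metrics converge to a cylinder whose flow becomes extinct at time $1$. By repeated use of pseudolocality, Shi's estimates and uniqueness, these flows converge to the shrinking cylinder on $[0,1-\theta]$.

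In the rescaled flow, $u/\sqrt{L}$ solves the heat equation and has gradient at most $1$. By interior estimates, its time derivative at $x$ is at most $C(\theta)t^{-1/2}$. Hence
\[
u(x,(1-\theta)L)\leq z_{0}+C(\theta)\sqrt{L}.
\]
Together with (\ref{ut}), this gives
\[
u(x,T+1)\leq z_{0}+C(\Lambda)\theta L+o(L).
\]
Comparing with (\ref{ulow}) and letting $L\rightarrow\infty$, we find $\eta/2\leq C(\Lambda)\theta$. This is false for small $\theta$. \textbf{q.e.d.}

\section{A reversed Cauchy--Schwarz inequality for rotationally symmetric curvature tensors\label{alg}}

\noindent\textbf{Proof of Lemma \ref{algebra}}. Normalize so that $R=1$, and choose an orthonormal basis $e_{0},\dots,e_{n-1}$ with $e_{0}$ radial. For a symmetric tensor $p$ let $\tau=\sum_{i\geq1}p_{ii}$. Then
\[
Q(p,p)=2a\Big(p_{00}\tau-\sum_{i\geq1}p_{0i}^{2}\Big)+b\Big(\tau^{2}-\sum_{i,j\geq1}p_{ij}^{2}\Big).
\]
Thus $Q$ is nonpositive on the hyperplane $\tau=0$, and so it is not positive definite on any $2$-plane. Since $Q(g,g)=R=1$, it must be nonpositive on the $Q$-orthogonal complement of $g$. Applying this to $p-Q(p,g)g$ gives
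\begin{equation}
Q(p,p)\leq Q(p,g)^{2}=\langle Rc,p\rangle^{2}. \label{rcs}
\end{equation}

The Ricci tensor has the eigenvalue $(n-1)a$ once, and the eigenvalue $a+(n-2)b$ with multiplicity $n-1$. Since $a\leq b$, the latter is the largest, and it equals $\frac{1}{n-1}-a$. Hence
\begin{equation}
|Rc|^{2}\leq\frac{1}{n-1}-a\leq\frac{1}{2}. \label{ric}
\end{equation}
By (\ref{rcs}), $V\leq2|Rc|^{2}\leq1-2a$. This is the first assertion.

Now let $\tr p=1$ and $|p|^{2}=c^{2}=\frac{3}{4}$. The trace-free parts of $Rc$ and $p$ satisfy
\[
|Rc^{\circ}|^{2}\leq\frac{1}{n(n-1)},\qquad|p^{\circ}|^{2}=\frac{3}{4}-\frac{1}{n}<\frac{n-1}{n}.
\]
Therefore
\[
\langle Rc,p\rangle\geq\frac{1}{n}-|Rc^{\circ}||p^{\circ}|>0,\qquad\langle Rc,p\rangle\leq|Rc||p|\leq\sqrt{\tfrac{3}{8}}<\tfrac{3}{4}.
\]
Combining these with (\ref{rcs}), we get
\[
Q(p,p)\leq\langle Rc,p\rangle^{2}<c^{2}\langle Rc,p\rangle .
\]
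So (\ref{adm}) holds strictly, and by (\ref{ric}) so does $|Rc|^{2}\leq\frac{2}{3}$. The normalized curvature tensors and the normalized tensors $p$ range over compact sets. Hence both inequalities persist on a neighborhood of the given family of curvature tensors. \textbf{q.e.d.}

\end{document}
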